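\documentclass[a4paper, oneside]{amsart}
\usepackage{amsthm, amsmath, amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{question}{Question}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\psl}{\operatorname{PSL}_2\R}

\title{The geometry of representations with positive volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine which representations of a punctured surface group into $\psl$ are holonomies of hyperbolic cone surfaces, when the cone angles at the punctures add up to at most $2\pi$ and extra cone points of angle $4\pi$ are allowed. On a sphere, all representations of positive volume are, which extends the geometrization of Deroin--Tholozan (DT) representations to every component of positive volume. In higher genus, the only exceptions come from pinching handles. For closed surfaces, this proves Goldman's conjecture on branched hyperbolic structures, in the strong form proposed by Deroin and Tholozan. We also show that the bound $2\pi$ is optimal, and that every DT representation is the holonomy of a cone sphere that unfolds without overlap.
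\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation and results}
A hyperbolic cone surface has positive area, so its holonomy has positive \emph{volume}, or Toledo number. This paper is about the converse. Let $S$ be a closed, connected, oriented surface of genus $g$, with a set $\PP$ of $n\ge 0$ marked points, and let $S'=S\setminus\PP$. Fix $\theta\in(0,2\pi)^\PP$. A \emph{$\theta$-representation} is a representation $\pi_1S'\to\psl$ that sends the loops around each $p\in\PP$ to rotations of angle $\theta_p$. We call it \emph{geometrizable} if it's the holonomy of a hyperbolic cone metric on $S$ that has angle $\theta_p$ at each $p$, and whose other singularities are \emph{whole}, meaning of angle $4\pi$. If there are $k$ whole singularities, the Gauss--Bonnet theorem gives
\begin{equation}\label{eq:GB}
\Vol(\rho)=2\pi(2g-2+n-k)-|\theta|,\qquad\text{where } |\theta|=\sum_{p\in\PP}\theta_p .
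\end{equation}

On a sphere with $|\theta|<2\pi$, each of the values $k=0,\ldots,n-3$ occurs~\cite{Tro91}. The representations whose volume corresponds to $k=n-3$ are the \emph{Deroin--Tholozan} (DT) representations. Deroin and Tholozan showed that they form a compact component and are geometrizable~\cite{DT19}. Fenyes and Maret then realized each of them by a cut-and-paste construction, called a hamantash assembly~\cite[Theorem~A]{FeMa}. That construction relies on every simple closed curve having elliptic holonomy, and it produces only DT representations. We replace its chain of triangles by a single polygon, and we reach every component of positive volume, in every genus.

There's one obstruction, which goes back to Tan~\cite{Tan94}. A \emph{pinch} is a representation obtained by crushing at least one handle of $S$ to a point, and then taking the holonomy of a hyperbolic orbifold structure on the resulting marked surface (Definition~\ref{def:pinch}).

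\begin{thmx}[Section~\ref{sec:main}]\label{thm:main}
Suppose $|\theta|\le2\pi$. A $\theta$-representation is geometrizable if and only if it has positive volume and isn't a pinch. In particular, on a sphere, every $\theta$-representation of positive volume is geometrizable.
\end{thmx}

The case $n=0$ has a long history. Goldman conjectured that a representation of a closed surface group with positive volume and dense image is always the holonomy of a branched hyperbolic metric~\cite[Conjecture~3.9]{Gol06}. Deroin and Tholozan proposed a strong form of this conjecture that also predicts the discrete exceptions~\cite[Conjecture~1]{DT26}. After partial results of Mathews~\cite{Mat12}, they proved it for $k=1$~\cite{DT26}. Faraco proved it for representations with discrete image~\cite{Far21,Far26}. Lin proved it for representations that send every simple closed curve to a hyperbolic element, and for almost every representation~\cite{Lin26}. Theorem~\ref{thm:main} gives the whole conjecture, because a pinch has all three properties listed below.

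\begin{corx}\label{cor:closed}
Let $S$ be closed and unmarked, of genus at least $2$. A representation $\rho\colon\pi_1S\to\psl$ of positive volume is the holonomy of a branched hyperbolic metric with simple branch points, unless it's unfaithful, its image $\Gamma$ is discrete, and $\Vol(\rho)$ is the area of $\HH/\Gamma$.
\end{corx}

The method also gives something new about DT representations. The nets built in~\cite{FeMa} may overlap themselves: Theorem~B there only keeps consecutive triangles apart. Let's say that a cone surface \emph{unfolds without overlap} if it can be cut, along a finite geodesic graph containing its singularities, into one open disk that develops injectively into the hyperbolic plane $\HH$.

\begin{thmx}[Section~\ref{sec:nets}]\label{thm:nets}
Every DT representation is the holonomy of a hyperbolic cone sphere that unfolds without overlap.
\end{thmx}

We don't claim that these spheres are hamantash assemblies. Finally, the bound in Theorem~\ref{thm:main} can't be raised, even if we discard all discrete representations.

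\begin{thmx}[Section~\ref{sec:sharp}]\label{thm:sharp}
For every $\varepsilon>0$, there's a $\theta$-representation of the four-punctured sphere, with $|\theta|<2\pi+\varepsilon$, that has positive volume and dense image but isn't geometrizable.
\end{thmx}

The idea behind Theorem~\ref{thm:main} is to cut $S$ open along a graph whose equivariant image in $\HH$ is as short as possible. If the boundary of a face crossed itself in $\HH$, we could add an edge of length zero at the crossing and erase an edge of positive length. A shortest graph therefore produces embedded polygons.

Several other ingredients are borrowed. Looking for a geometric point in a mapping class group orbit closure is Kapovich's approach to Haupt's theorem~\cite{Kap20}. Deroin and Tholozan minimize harmonic energy instead of length, and they also meet limits with collapsed pieces~\cite{DT26}. Shortest spines of Riemannian surfaces are studied in~\cite{MNPR}. Our slit surgery is the conical cut and paste of~\cite{CDF14,FeMa}, and surgeries that restore pinched handles appear in Faraco's work~\cite{Far26}.

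\subsection{Structure of the paper}
Section~\ref{sec:background} fixes conventions. In Section~\ref{sec:polygon}, we study shortest graphs, with no assumption on $\theta$. They give cone surfaces in which some subsurfaces of $S$ have collapsed to points, and Section~\ref{sec:building} explains how to restore those subsurfaces. We prove Theorems~\ref{thm:main} and~\ref{thm:nets} in Section~\ref{sec:geometrizing}, and Theorem~\ref{thm:sharp} in Section~\ref{sec:sharp}.

\section{Background}\label{sec:background}
\subsection{Review of cone metrics and their holonomies}
Our developing maps preserve orientation and satisfy $\dev\circ\gamma=\rho(\gamma)\circ\dev$. A counterclockwise loop around a cone point of angle $\theta_p$ then has a counterclockwise rotation of angle $\theta_p$ as its holonomy. This is the mirror image of the convention in~\cite{FeMa}, where the rotation angles are $\alpha_p=2\pi-\theta_p$. The standing assumption on $\alpha$ there is $|\theta|<2\pi$.

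Let $\widehat S$ be the universal cover of $S'$ with its punctures filled in. For a $\theta$-representation $\rho$, a \emph{section} is a $\rho$-equivariant map to $\HH$, defined on $\widehat S$ or on the preimage of a subset of $S$. It must send each lift of a marked point to the center of the corresponding rotation. Over $S'$, it's a section of the flat $\HH$-bundle defined by $\rho$. It's \emph{flat} if it's locally constant.

To compute $\Vol(\rho)$, triangulate $S$ with $\PP$ among the vertices, choose a section over the vertices, and add up the signed areas of the resulting geodesic triangles. The result doesn't depend on the choices. It's continuous in $\rho$, and it's invariant under conjugation and mapping classes; see~\cite{BIW10,DT19}. For the holonomy of a cone metric, it's the area.

Let $\Orb(\rho)$ be the closure, in $\operatorname{Hom}(\pi_1S',\psl)$, of the orbit of $\rho$ under conjugation and the pure mapping class group. Each $\sigma\in\Orb(\rho)$ is a $\theta$-representation with $\Vol(\sigma)=\Vol(\rho)$ and $\Orb(\sigma)\subset\Orb(\rho)$. We'll need two standard facts. The first is the Ehresmann--Thurston principle.

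\begin{lem}\label{lem:open}
If $\sigma$ is geometrizable, so are all nearby $\theta$-representations, with the same number of whole singularities. Hence $\rho$ is geometrizable as soon as some element of $\Orb(\rho)$ is.
\end{lem}
\begin{proof}
Take a geodesic triangulation with the singularities among its vertices. When we perturb $\sigma$, we can move the developed vertices continuously and equivariantly. The triangles stay positively oriented, so they still glue to a cone surface. Its cone angles vary continuously and are fixed modulo $2\pi$, so they don't change.
\end{proof}

\begin{lem}\label{lem:onto}
The developing map of a closed hyperbolic cone surface, extended over the cone points, is onto $\HH$.
\end{lem}
\begin{proof}
A small ball around any point, singular or not, develops onto a ball with the same radius. By compactness, there's an $r>0$ such that the image contains the $r$-ball around each of its points.
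\end{proof}

\subsection{Review of tubes and pinches}\label{sec:tubes}
Take a flat $\HH$-bundle over a marked surface, possibly disconnected. Choose two distinct unmarked points $x,y$ and an orientation-preserving isometry between their fibers. We \emph{attach a tube} by removing small disks around the \emph{feet} $x,y$ and gluing in an annulus, over which the bundle is trivial and identifies the two fibers by the given isometry. This preserves the total volume. A representation that kills a simple closed curve arises in this way, with the curve as the core of the tube.

Lifts $\tilde x,\tilde y$ to the universal covers identify the two fibers with $\HH$, turning the isometry into an element $T\in\psl$, the \emph{transport}. For a fixed $T$, \emph{we can move $\tilde x$ and $\tilde y$ anywhere}, as long as their projections are distinct, and change the new representation only by conjugation and a homeomorphism. Indeed, we can drag the feet along paths that avoid the marked points and never make them collide, and extend this motion to an isotopy. The same goes for several tubes at once.

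If the original surface is connected, with holonomy group $\Gamma$, the new holonomy group is generated by $\Gamma$ and the transports. Changing the lift of $y$ multiplies $T$ by an arbitrary element of $\Gamma$.

\begin{defn}\label{def:pinch}
An \emph{orbifold} is a closed hyperbolic cone surface whose cone angles all have the form $2\pi/m$, with $m$ an integer. A \emph{pinch} is a $\theta$-representation obtained from the holonomy of an orbifold by attaching one or more tubes with transport $1$.
\end{defn}

By moving all the feet into one disk, we see that a pinch is a representation of a connected sum $S_1\#S_2$ which is an orbifold holonomy on $S_1$ and trivial on $S_2$, where $S_2$ is unmarked and has positive genus.

\begin{lem}[cf.~\cite{Tan94}]\label{lem:pinch}
A pinch isn't geometrizable.
\end{lem}
\begin{proof}
Its image $\Gamma$ is a cocompact Fuchsian group, and its volume is the area of $\HH/\Gamma\cong S_1$. A developing map would descend to a branched covering $S\to\HH/\Gamma$, of degree one by comparison of areas. This would be a homeomorphism, but $S$ has larger genus than $S_1$.
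\end{proof}

\section{Finding an embedded polygon}\label{sec:polygon}
\subsection{Shortest scaffolds}
\begin{defn}
A \emph{scaffold} for $\rho$ is a finite graph $G\subset S$ together with a section $f$ over $G$ that maps each edge to a geodesic segment. The marked points must be vertices, and the \emph{faces}, meaning the components of $S\setminus G$, must be open disks. The \emph{length} of an edge is the length of its image. An edge is \emph{null} if its length is zero, and \emph{long} otherwise. A scaffold is \emph{shortest} if no scaffold for the same representation has smaller total length.
\end{defn}

\begin{lem}\label{lem:exists}
Some $\sigma\in\Orb(\rho)$ has a shortest scaffold.
\end{lem}
\begin{proof}
Let $L$ be the infimum of the lengths of scaffolds for $\rho$. It's invariant under conjugation and mapping classes. Without increasing length, we can erase an edge between two different faces, prune an unmarked leaf, or straighten away an unmarked vertex of valence two. When no such move remains, Euler's formula bounds the number of edges. That leaves finitely many graphs up to orientation-preserving homeomorphisms fixing $\PP$ pointwise.

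We can therefore find one graph $G$, representations $\rho_j$ in the orbit of $\rho$, and scaffolds $(G,f_j)$ for $\rho_j$ whose lengths tend to $L$. Conjugate so that every $f_j$ sends a chosen vertex $v$ of the preimage $\widehat G\subset\widehat S$ to the same point $o$. Since $\widehat G$ is connected and edge lengths are bounded, the image of each vertex stays bounded. In particular, $\rho_j(\gamma)o=f_j(\gamma v)$ stays bounded for each $\gamma$. A subsequence converges to a representation $\sigma$ with a scaffold of length $L$.

If $\sigma$ had a scaffold of length less than $L$, perturbing its vertices would give one for $\rho_j$ when $j$ is large. This contradicts the definition of $L$.
\end{proof}

We view each face $F$ as the interior of an abstract closed disk, and we write $\partial F$ for the boundary circle of that disk. This circle is divided into \emph{sides}, and each edge of $G$ contributes two sides in all. A point $x$ inside a side has a \emph{twin} $\bar x$ on the other side of the same edge. Lifting $F$ to $\widehat S$ gives a closed polygonal curve $f_F\colon\partial F\to\HH$. If $F$ has long sides, its \emph{corners} are the components left when we remove the open long sides from $\partial F$. Each corner is a point or a chain of null sides, so it maps to a single point.

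Subdividing an edge keeps a scaffold shortest. So does adding a null edge across $F$, between two points of $\partial F$ with the same image.

\begin{lem}\label{lem:local}
A shortest scaffold has the following properties.
\begin{enumerate}
\item[(a)] The two sides of a long edge belong to the same face.
\item[(b)] If the two long sides at a corner reach it along different half-edges of $G$, their images make an angle $\psi\in[0,\pi]$ of at least $2\pi/3$.
\end{enumerate}
\end{lem}
\begin{proof}
If (a) failed, we could erase the edge. Part (b) is the classical Steiner tree argument. Let $o$ be the image of the corner, and mark points $x,y$ on the two sides at a small distance from it. Put a new vertex $z$ in the face, and join it to $x$, to $y$, and to a vertex in the corner. This cuts off two small faces. Consider the segments from $x$ and from $y$ to the corner. Each borders one of the small faces. Since the half-edges are different, each has the remaining face on its other side. Erasing both segments therefore leaves a scaffold. If we map $z$ to $o$, this scaffold has the original length. Moving the image of $z$ along the bisector changes the length at the rate $1-2\cos(\psi/2)$, which can't be negative.
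\end{proof}

By (a), each long edge $e$ of a face $F$ has a \emph{side pairing} $s_e$. This is the holonomy of the loop that crosses $e$ once and otherwise stays in $F$. It satisfies $f_F(\bar x)=s_ef_F(x)$ along one side of $e$.

\subsection{Sorting the faces}
\begin{prop}\label{prop:faces}
By subdividing edges and adding null edges, we can arrange that each face $F$ of a shortest scaffold is one of the following:
\begin{itemize}
\item a \emph{null face}, which has no long sides;
\item a \emph{tube face}, whose only long sides are the two sides of an edge $e$ with $s_e=1$;
\item a \emph{polygon face}, which has long sides, and for which $f_F$ becomes injective once each corner is collapsed to a point.
\end{itemize}
\end{prop}
\begin{proof}
First, whenever a side pairing $s_e\ne1$ fixes an interior point of the image of its side, subdivide $e$ there. This happens at most once per edge. Next, as long as some face has two different corners with the same image, join them by a null edge. Each step increases the number of faces with long sides, so the process stops. By Lemma~\ref{lem:local}(a), the two sides of a long edge are never separated, so the side pairings don't change.

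Now let $F$ be neither a null face nor a polygon face. There are distinct points $x,y\in\partial F$ with the same image, with $x$ inside a side of a long edge $e$.

Suppose $y\ne\bar x$. Choose a short interval $I$ around $x$ such that neither $I$ nor its twin $\bar I$ contains $y$. Subdivide, and join $x$ to $y$ by a null edge. The two halves of $I$ now belong to different faces, while all of $\bar I$ belongs to one face. One half of $I$ thus contradicts Lemma~\ref{lem:local}(a).

So $y=\bar x$. Then $s_e$ fixes $f_F(x)$, and our first step ensures that $s_e=1$. Corresponding endpoints of the two sides of $e$ then have the same image, and our second step ensures that they lie in the same corner. This leaves no room for other long sides, so $F$ is a tube face.
\end{proof}

From now on, we assume that shortest scaffolds have this form. For a polygon face $F$, the Jordan curve $f_F$ bounds a polygon $D_F\subset\HH$. Each side pairing preserves the orientation of $\HH$ and reverses the direction of travel along $\partial D_F$, so it carries the inner side of one edge of $D_F$ to the outer side of the paired edge. Gluing the edges thus gives a closed cone surface $X_F$, which develops onto the translates of $D_F$ by the group that the side pairings generate. Null faces and tube faces enclose no area, so
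\begin{equation}\label{eq:areas}
\Vol(\sigma)=\sum_{\text{polygon faces }F}\pm\operatorname{area}(D_F),
\end{equation}
with a plus sign when $f_F$ runs counterclockwise. The next two propositions will let us rule out cancellation in this sum.

\subsection{Counting the polygons}
Let $W$ be a closed regular neighborhood of the union of the vertices, null edges and null faces. After reparameterizing the long edges so that $f$ is constant on their ends inside $W$, we can extend $f$ to a flat section over $W$. The boundary of $W$ consists of arcs that cut off the corners of the faces. By Lemma~\ref{lem:local}(a), each component of $\partial W$ meets only one face.

\begin{prop}\label{prop:one}
A shortest scaffold with no tube faces has at most one polygon face.
\end{prop}
\begin{proof}
Suppose there's more than one. Since $S$ is connected, some component of $W$ has boundary circles $c,c'$ that meet different polygon faces $F,F'$. Join $c$ to $c'$ by an embedded arc in $W\setminus\PP$, and lift the arc to $\widehat S$. The flat section maps it to a point $o$. The long edges that cross the lifts of $c$ and $c'$ through its endpoints leave $o$ in two sequences of directions, $(u_i)_{i\in\Z}$ and $(u'_j)_{j\in\Z}$.

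We claim that \emph{every $u_i$ makes an angle of at least $2\pi/3$ with every $u_j'$}. Slide the ends of the arc along $c$ and $c'$, winding as often as needed, to get an embedded arc $a$ whose lift joins the two edges in question. We're free to replace $G\cap W$ by any graph of null edges that contains $\partial W$ and $\PP$ and cuts $W$ into disks. Choose one that contains $a$ and has a thin rectangle along $a$ as a face. Erasing the two ends of the rectangle merges it with $F$ and $F'$ into one disk, in which $a$ is a corner between the two edges. The scaffold is still shortest, so Lemma~\ref{lem:local}(b) proves the claim.

In particular, the directions $u_i$ all lie in an arc of length $2\pi/3$, opposite to $u_0'$. They're permuted by the holonomy of $c$, which is a rotation around $o$, so that rotation must be trivial. Now $u_0$ and $u_1$ are the directions of adjacent sides of an embedded polygon, so $u_0\neq u_1$. Since $c$ has trivial holonomy, they come from different half-edges. By Lemma~\ref{lem:local}(b), they make an angle of at least $2\pi/3$. The same holds for $u_0'$ and $u_1'$. We've found four directions in a plane at mutual angles of at least $2\pi/3$, which is impossible.
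\end{proof}

A tube face and its long edge together form an annulus with trivial holonomy. If the core of this annulus separates $S$, then $\sigma$ is obtained from representations $\sigma_1,\sigma_2$ of two marked surfaces $S_1,S_2$ by attaching a tube between them. We conjugate $\sigma_2$ to make the transport $1$.

\begin{prop}\label{prop:separating}
In this situation, $S_2$ isn't an unmarked sphere. If $\Vol(\sigma_1)\ne0$, then the image of $\sigma_2$ fixes a point of $\HH$.
\end{prop}
\begin{proof}
Erasing the long edge $e$ of the tube face leaves scaffolds $G_1,G_2$ for $\sigma_1,\sigma_2$. If $S_2$ were an unmarked sphere, $G_1$ would be a shorter scaffold for $\sigma$.

Let $K_i\subset\HH$ be the image of the full preimage of $G_i$ in $\widehat S_i$. It's connected and $\sigma_i$-invariant. Suppose $K_1$ meets $K_2$. Choose lifted points of $G_1$ and $G_2$ with the same image, and make them vertices. Move the feet of the tube into lifted faces adjacent to these points, as in Section~\ref{sec:tubes}. We can then join the two points by a null edge through the tube. This gives a scaffold for $\sigma$ which is shorter by the length of $e$, a contradiction. So $K_1$ and $K_2$ are disjoint.

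If $\Vol(\sigma_1)\ne0$, then $G_1$ has a polygon face $F$. By Lemma~\ref{lem:onto} for $X_F$, the $\sigma_1$-translates of $D_F$ cover $\HH$. Their boundaries lie in $K_1$, so $K_2$ is trapped inside one of them. Thus $K_2$ is bounded, and $\sigma_2$ fixes its circumcenter.
\end{proof}

\section{Building hyperbolic cone surfaces}\label{sec:building}
\subsection{Collapsed structures}
In this section and the next, we assume that $|\theta|\le2\pi$.

\begin{defn}
A \emph{collapsed structure} for $\rho$ consists of a section $f$ over $S$ and a compact subsurface $W\subsetneq S$, with no marked points on $\partial W$, that satisfy the following conditions.
\begin{itemize}
\item The section is flat over $W$.
\item Over $S\setminus W$, it's the developing map of a cone metric with angle $\theta_p$ at each $p\in\PP\setminus W$, whose other singularities are whole.
\item This metric completes to a closed cone surface by adding one point for each component of $\partial W$, and that component is the circle of directions at the added point.
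\end{itemize}
The components of $W$ are called \emph{ghosts}. The last condition assigns an \emph{angle} to each arc or component of $\partial W$.
\end{defn}

\begin{lem}\label{lem:collapsed}
If $\sigma$ has positive volume and a shortest scaffold with no tube faces, then it has a collapsed structure.
\end{lem}
\begin{proof}
By Proposition~\ref{prop:one} and~\eqref{eq:areas}, there's exactly one polygon face $F$, and $f_F$ runs counterclockwise. Take $W$ as in that proposition. Extend $f$ over $F\setminus W$ by an orientation-preserving homeomorphism onto the interior of $D_F$, matching each arc of $\partial W$ with the directions at the corresponding vertex. The completed surface is $X_F$.
\end{proof}

\subsection{Cutting and pasting through a ghost}
\begin{lem}\label{lem:slit}
In a collapsed structure for $\rho$, let $a$ be a properly embedded arc in $W\setminus\PP$. Suppose the endpoints of a lift of $a$ develop to the same direction in $\HH$. Then $\rho$ has a collapsed structure whose ghosts are obtained by cutting $W$ along $a$. The angle of each new boundary circle is the total angle of the arcs of $\partial W$ that it contains.
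\end{lem}
\begin{proof}
Extend $a$ at both ends by geodesic segments of the same small length, in the directions given by its endpoints. We get an embedded arc $\hat a\colon[-1,1]\to S'$. Trivialize the flat bundle over a disk $U\subset S'$ around $\hat a$. By hypothesis, we can parameterize so that $f(\hat a(t))=f(\hat a(-t))$, with $a$ corresponding to $[-\frac12,\frac12]$.

Cut along $\hat a$, and glue each of the two lips to itself by $t\sim-t$. This turns $U$ into another disk with the same boundary, and $f$ descends to it. Identifying the new disk with $U$, relative to the boundary, gives a new section of the same flat bundle.

Outside $W$, we've opened two slits and glued the left lip of each to the right lip of the other. The new section is still a developing map there, and the two tips have merged into a whole singularity. Inside $W$, we've cut along $a$ and zipped up each copy of $a$. Zipping doesn't change the topology of the cut surface, and it joins the arcs of $\partial W$ end to end.
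\end{proof}

\begin{prop}\label{prop:planar}
If $\rho$ has a collapsed structure whose ghosts all have genus zero, then $\rho$ is geometrizable.
\end{prop}
\begin{proof}
If a ghost has two boundary circles, join them by an embedded arc. As we slide one end around its circle, as many times as we like, the developed direction turns through every angle. We can therefore meet the hypothesis of Lemma~\ref{lem:slit} and merge the two circles. Repeating this turns every ghost into a disk.

Consider a disk ghost with angle $\beta$ and set of marked points $Q$. Its holonomy consists of rotations around one point, so
\[
\beta=\sum_{p\in Q}\theta_p+2\pi d
\]
for some integer $d$. Since $\beta>0$ and $|\theta|\le2\pi$, we have $d\ge0$ and $|Q|+d\ge1$.

Suppose $|Q|+d\ge2$. If $Q$ contains a point $p$, then $\theta_p<\beta$. Choose a boundary arc of angle $\theta_p$, and join its endpoints by an arc $a$ so that the two arcs enclose $p$ and no other marked point. Following the boundary arc counterclockwise turns the developed direction by $\theta_p$. The endpoint reached in this way is the image, under a loop around $p$, of the endpoint reached by following $a$. That loop also acts by a rotation of angle $\theta_p$. So $a$ satisfies the hypothesis of Lemma~\ref{lem:slit}, and we can split off a disk of angle $\theta_p$ containing $p$. If $Q$ is empty, we split off an unmarked disk of angle $2\pi$ in the same way.

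Eventually $|Q|+d=1$ for every ghost. Each ghost is then an unmarked disk of angle $2\pi$, or a disk of angle $\theta_p$ with one marked point $p$. Shrinking these disks to points gives the cone metric we want.
\end{proof}

\subsection{Attaching tubes}
\begin{prop}\label{prop:tubes}
Let $\rho$ be obtained by attaching one or more tubes to a geometrizable representation, with cone surface $X$ and image $\Gamma$. Then $\rho$ is geometrizable, unless $X$ is an orbifold and all the transports lie in $\Gamma$. In that case, $\rho$ is a pinch.
\end{prop}
\begin{proof}
Start with one tube, of transport $T$. Suppose there are non-singular points $\tilde x,\tilde y$ of the universal cover, with different projections to $X$, such that $\dev(\tilde y)=T\dev(\tilde x)$. Put the feet there. The developing map then extends over the tube as a flat section. This is a collapsed structure with one annular ghost, so Proposition~\ref{prop:planar} applies.

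Suppose there are no such points. For all $z\in\HH$ outside a countable set, the fibers $\dev^{-1}(z)$ and $\dev^{-1}(Tz)$ consist of non-singular points. They're non-empty by Lemma~\ref{lem:onto}, so their union must project to a single point of $X$. It follows that $Tz\in\Gamma z$. Since $\Gamma$ is countable, $T$ agrees with one element of $\Gamma$ at two points, so $T\in\Gamma$. Also, start at a generic point near a cone point and turn by $2\pi$ around the cone point. This doesn't change the developed image, so it must bring us back to the same point of $X$. Every cone angle therefore divides $2\pi$, and $X$ is an orbifold.

With several tubes, outside the exceptional case, we can geometrize one of them by the argument above. The resulting surface has larger genus and the same area, so it has whole singularities by~\eqref{eq:GB}. It's therefore not an orbifold, and we can attach the remaining tubes one by one. In the exceptional case, changing the lifts of the feet makes every transport $1$.
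\end{proof}

\section{Geometrizing representations}\label{sec:geometrizing}
\subsection{Turning handles into tubes}
\begin{lem}\label{lem:handle}
Let $H\subset S'$ be a one-holed torus on which $\rho$ takes values in a one-parameter subgroup $\Lambda\subset\psl$. Then some $\sigma\in\Orb(\rho)$ agrees with $\rho$ outside $H$, takes values in $\Lambda$ on $H$, and kills a non-separating simple closed curve in $H$. If $\rho$ is non-trivial on $H$, we can keep $\sigma$ non-trivial on $H$.
\end{lem}
\begin{proof}
Parameterize $\Lambda$ by $\R$ so that $1\in\R$ gives a non-trivial element. The restriction of $\rho$ to $H$ is described by a vector $(s,t)\in\R^2$. Mapping classes supported in $H$ act on this vector through $\operatorname{SL}_2\Z$, and they leave the rest of $\rho$ alone. If $s,t$ are rationally dependent, we can make $s=0$. Otherwise, the Euclidean algorithm makes $s$ non-zero and arbitrarily small, and adding a multiple of $s$ brings $t$ within $|s|$ of $1$. In the limit, we get $(0,1)$.
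\end{proof}

\subsection{Escaping from a pinch}
Our search for a shortest scaffold might end at a pinch, even if it didn't start at one. The next proposition deals with that possibility.

\begin{prop}\label{prop:escape}
If $\Orb(\rho)$ contains a pinch and $\rho$ isn't a pinch, then $\rho$ is geometrizable.
\end{prop}
\begin{proof}
Let $\rho_j$ be representations in the orbit of $\rho$ that converge to a pinch $\sigma$. Write $S=S_1\#S_2$ as after Definition~\ref{def:pinch}, and correspondingly write $\pi_1S'=A_1*_{\langle c\rangle}A_2$. Then $\sigma(A_2)=1$, and $\Gamma=\sigma(A_1)$ is a cocompact Fuchsian group. Fix a Riemannian metric on $\psl$, a norm on its Lie algebra, and finite generating sets of $A_1$ and $A_2$. For a $\theta$-representation $\tau$ near $\sigma$, let
\[
x(\tau)=\max_u\operatorname{dist}(\tau(u),\sigma(u)),\qquad w(\tau)=\max_v\|\log\tau(v)\|,
\]
where $u$ runs over the generators of $A_1$ and $v$ over those of $A_2$. By Lemma~\ref{lem:open}, there's an $\eta>0$ with the following property:
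\begin{equation}\label{eq:near}
\text{if $x(\tau)\le\eta$ and $\tau(c)=1$, then $\tau$ induces an orbifold holonomy on $S_1$.}
\end{equation}
Since $\rho$ isn't a pinch, it follows that $w(\rho_j)>0$ for large $j$. We'll magnify $w$ while keeping $x$ small.

For $\gamma\in A_1$, push the disk where $S_2$ is attached around the corresponding loop of $S_1$, and extend by the identity over $S_2$~\cite[\S4.2]{primer}. With the right direction of pushing, this mapping class fixes $A_2$ and acts on $A_1/\langle\!\langle c\rangle\!\rangle$ as conjugation by $\gamma^{-1}$. Composing with conjugation by $\gamma$ gives an automorphism $\Phi_\gamma$ such that
\[
\Phi_\gamma(v)=\gamma v\gamma^{-1}\quad(v\in A_2),\qquad \Phi_\gamma(u)u^{-1}\in\langle\!\langle c\rangle\!\rangle\quad(u\in A_1).
\]

The group $\Gamma$ contains hyperbolic elements with different axes, so no non-zero vector in the Lie algebra has a bounded $\Gamma$-orbit. By compactness of the unit sphere, there's a finite set $\mathcal F\subset A_1$ such that every vector $\xi$ satisfies $\|\Ad(\sigma(\gamma))\xi\|\ge3\|\xi\|$ for some $\gamma\in\mathcal F$. After shrinking $\eta$, we get a constant $K\ge2$ with the following property. Whenever $x(\tau),w(\tau)\le\eta$, there's a $\gamma\in\mathcal F$ for which $\tau'=\tau\circ\Phi_\gamma$ satisfies
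\[
2w(\tau)\le w(\tau')\le Kw(\tau),\qquad x(\tau')\le x(\tau)+Kw(\tau).
\]
The first estimate holds because $\log\tau'(v)=\Ad(\tau(\gamma))\log\tau(v)$. The second holds because each $\Phi_\gamma(u)u^{-1}$ is a fixed product of conjugates of $c^{\pm1}$, and $\tau(c)$ is within $O(w(\tau))$ of the identity.

Let $\delta=\eta/(3K)$. Start from $\rho_j$, with $j$ large, and repeat this step until $w\ge\delta$ for the first time. Call the result $\tau_j$. The earlier values of $w$ at least double at each step, so they sum to at most $2\delta$. Hence $x$ never exceeds $x(\rho_j)+2K\delta\le\eta$, and every step is allowed. We end up with
\[
\delta\le w(\tau_j)\le K\delta,\qquad x(\tau_j)\le\eta.
\]
Let $\tau\in\Orb(\rho)$ be a subsequential limit of the $\tau_j$.

On the free group $A_2$, each $\tau_j$ is conjugate to $\rho_j$, which tends to the trivial representation. So $\tau|_{A_2}$ has a lift to $\operatorname{SL}_2\R$ in which every trace is $2$, and its image therefore lies in a one-parameter group of parabolics. It's non-trivial because $w(\tau)\ge\delta$. Since $c$ is a product of commutators in $A_2$, we have $\tau(c)=1$. By~\eqref{eq:near}, $\tau$ induces an orbifold holonomy on $S_1$.

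Apply Lemma~\ref{lem:handle} to each handle of $S_2$. We get an element of $\Orb(\rho)$ which is obtained from an orbifold holonomy by attaching tubes, and whose image contains a non-trivial parabolic. A cocompact Fuchsian group has no parabolics, so some transport lies outside the orbifold group. Proposition~\ref{prop:tubes} and Lemma~\ref{lem:open} finish the proof.
\end{proof}

\subsection{Realizing a prescribed holonomy}\label{sec:main}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
A geometrizable representation has positive volume, and it isn't a pinch by Lemma~\ref{lem:pinch}. For the converse, we use induction on $g+n$. There's nothing to prove when $g+n=0$. Let $\rho$ have positive volume and not be a pinch. By Lemma~\ref{lem:open} and Proposition~\ref{prop:escape}, it's enough to find an element of $\Orb(\rho)$ that's either geometrizable or a pinch.

\emph{Case 1: some $\sigma\in\Orb(\rho)$ kills a non-separating simple closed curve.} Then $\sigma$ is obtained by attaching a tube to a representation in genus $g-1$ with the same volume. By induction, that representation is geometrizable or a pinch. Either way, $\sigma$ is obtained by attaching tubes to a geometrizable representation, and Proposition~\ref{prop:tubes} applies.

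\emph{Case 2: no element of $\Orb(\rho)$ kills such a curve.} By Lemma~\ref{lem:handle}, no element of $\Orb(\rho)$ fixes a point of $\HH$ when restricted to a subsurface of positive genus. Use Lemma~\ref{lem:exists} to choose $\sigma\in\Orb(\rho)$ with a shortest scaffold.

If there are no tube faces, Lemma~\ref{lem:collapsed} gives a collapsed structure for $\sigma$. Its ghosts must have genus zero, so $\sigma$ is geometrizable by Proposition~\ref{prop:planar}.

If there's a tube face, its core must separate. Label the two sides so that $\Vol(\sigma_1)>0$. By Proposition~\ref{prop:separating}, $\sigma_2$ fixes a point $o$, so $S_2$ is a sphere, and it has at least one marked point. The angles at its marked points add up to a multiple of $2\pi$. This forces $|\theta|=2\pi$, with all the marked points on $S_2$. The representation $\sigma_1$ kills no non-separating simple closed curve, so it isn't a pinch. By induction, it's geometrizable. Using Lemma~\ref{lem:onto}, move the foot of the tube on $S_1$ to a point that develops to $o$. The developing map then extends as a flat section over the tube and $S_2$. This is a collapsed structure with one disk ghost, so $\sigma$ is geometrizable by Proposition~\ref{prop:planar}.
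\end{proof}

\subsection{Unfolding without overlap}\label{sec:nets}
We'll use a theorem of Bouilly, Faraco and Maret: the pure mapping class group orbit of the conjugacy class of a DT representation is either finite or dense in its DT component~\cite[Theorem~A]{BFM}.

\begin{proof}[Proof of Theorem~\ref{thm:nets}]
Let $\rho$ be a DT representation, so $g=0$, $n\ge3$ and $\Vol(\rho)=2\pi-|\theta|>0$. It's enough to find a collapsed structure for $\rho$ itself whose cone surface is glued from one embedded polygon $D$, with the ghosts at the vertices. Indeed, the surgeries in Proposition~\ref{prop:planar} only cut along finitely many short segments that start at vertices of $D$. The interior of $D$, with these segments removed, is then the disk we want.

Suppose the orbit is finite. Then every element of $\Orb(\rho)$ differs from $\rho$ by a mapping class and a conjugation, so $\rho$ has a shortest scaffold. We saw in Case~2 above that a tube face forces $|\theta|=2\pi$. There are therefore no tube faces, and the proof of Lemma~\ref{lem:collapsed} gives the structure we need.

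Suppose the orbit is dense. Having a scaffold with no null edges, whose only face is a counterclockwise polygon face, is an open and invariant condition. It also gives the structure we need. So we only have to find one DT representation that satisfies it.

Choose angles $\omega_p\in(0,2\pi-\theta_p)$ that sum to $2\pi$. By~\eqref{eq:cos}, for each $R>0$ there's a unique triangle $OMC_p$ with $|OM|=R$, angle $\omega_p/2$ at $O$, and angle $\theta_p/2$ at $C_p$. Double it along $OC_p$, and arrange the $n$ resulting kites around $O$. They form an embedded, star-shaped $2n$-gon. As $R$ goes from $0$ to $\infty$, its area varies continuously from $0$ to $2\pi(n-1)-|\theta|$. Choose $R$ to make the area $2\pi-|\theta|$, and glue together the two sides at each $C_p$. We get a cone sphere with angle $\theta_p$ at $C_p$ and one more vertex, whose angle is $2\pi(n-2)$ by Gauss--Bonnet. Its holonomy is a $\theta$-representation of volume $2\pi-|\theta|$, so it's a DT representation.
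\end{proof}

\section{Allowing larger cone angles}\label{sec:sharp}
When $|\theta|>2\pi$, the integer $d$ in the proof of Proposition~\ref{prop:planar} can be negative. We now show that this is a real obstruction, using a trace growth argument in the style of Bowditch~\cite{Bow98}.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Fix a small $t>0$, and let $\beta>0$ be a much smaller irrational multiple of $\pi$. The double of a triangle with angles $(\beta/2,t/2,t/2)$ has holonomy given by rotations $r,r_3,r_4$, of angles $\beta,t,t$, with $rr_3r_4=1$. Let $r_1,r_2$ be the rotations of angles $\pi$ and $\pi+\beta$ around the center of $r$, so $r_1r_2=r$. On the standard generators of a sphere with punctures $p_1,\ldots,p_4$, define $\rho(c_i)=r_i$. Then
\[
|\theta|=2\pi+\beta+2t,\qquad\Vol(\rho)=2\pi-\beta-2t>0 .
\]
The closure of the image strictly contains the group of rotations around the center of $r$. That's a maximal subgroup of $\psl$, so the image is dense.

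Write $|a|=|\tr\rho(a)|$, and let $b=c_1c_2$. We claim that \emph{$|a|\ge10$ for every essential, non-peripheral simple closed curve $a\ne b$}. These curves, together with $b$, are the vertices of the Farey tessellation. The neighbors of $b$ are the images of $c_1c_3$ and $c_2c_3$ under powers of the Dehn twist along $b$, and this twist fixes $\rho$. By~\eqref{eq:cos}, the distance between the centers of $r$ and $r_3$ tends to infinity as $\beta\to0$. By~\eqref{eq:trace}, we can therefore choose $\beta$ so that the claim holds for all neighbors of $b$.

Now move away from $b$ through the tessellation. Suppose we cross an edge $\{x,y\}$ with $|x|,|y|\ge10$, leaving behind a vertex $z$ with $|z|\le m=\max(|x|,|y|)$. By~\eqref{eq:fricke}, the new vertex $z'$ satisfies
\[
|z'|\ge10m-m-8\ge m.
\]
The same hypotheses then hold at the next two edges. They hold at the start because $|b|\le2$, so the claim follows.

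Suppose $\rho$ is geometrizable. By~\eqref{eq:GB}, the cone sphere has no whole singularities. Let $\ell$ be the largest radius of an embedded open cone around $p_1$. This cone has area $\pi(\cosh\ell-1)<2\pi$, so $\cosh\ell<3$. At radius $\ell$, we find either a geodesic arc of length $\ell$ from $p_1$ to another cone point $p_j$, or a simple geodesic loop of length $2\ell$ based at $p_1$ that avoids the other cone points. There are no hyperbolic monogons, so such a loop has cone points on both sides. One side then contains exactly one, which we call $p_j$.

Thicken the arc, or that side of the loop, to a disk $N$ containing $p_1$ and $p_j$. The holonomy of $\partial N$ is the product of a rotation around the developed image $o$ of $p_1$ and a rotation around a developed image of $p_j$. In both cases, the second rotation moves $o$ by a distance in $(0,2\ell]$. So $|\partial N|\le2\cosh\ell<6$, and the claim shows that $\partial N=b$. But then the holonomy of $N$ is conjugate to $\langle r_1,r_2\rangle$, so all of it fixes $o$. This is a contradiction.
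\end{proof}

In this example, two marked points \emph{collide}: they're joined by a simple arc whose lifted endpoints have the same center of rotation. We don't know whether there are other obstructions.

\begin{question}
For arbitrary $\theta$, is every $\theta$-representation of positive volume geometrizable, provided that it isn't a pinch and no two marked points collide?
\end{question}

\appendix
\section{Trigonometric and trace formulas}
In a hyperbolic triangle with angles $A,B,C$, the side opposite $C$ has length $\ell$ given by
\begin{equation}\label{eq:cos}\tag{C}
\cosh\ell=\frac{\cos C+\cos A\cos B}{\sin A\sin B}.
\end{equation}
If $r,r'$ are rotations of angles $\varphi,\varphi'$ whose centers are at distance $\ell$, then
\begin{equation}\label{eq:trace}\tag{T}
|\tr(rr')|=2\left|\cos\tfrac\varphi2\cos\tfrac{\varphi'}2-\sin\tfrac\varphi2\sin\tfrac{\varphi'}2\cosh\ell\right|.
\end{equation}
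On a four-punctured sphere, let $\{x,y,z\}$ and $\{x,y,z'\}$ be adjacent Farey triangles. For a representation into $\operatorname{SL}_2\R$, the Fricke relation (see~\cite{BG99}) gives
\begin{equation}\label{eq:fricke}\tag{F}
\tr z+\tr z'=-\tr x\,\tr y+t_1t_2+t_3t_4,
\end{equation}
where $t_1,\ldots,t_4$ are the peripheral traces in a suitable order.

\end{document}
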